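\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\bt}{b^{(2)}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmGrowth}{Theorem \ref{thm:growth}}
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{corChar}{Corollary \ref{cor:char}}
\newtheorem*{corWild}{Corollary \ref{cor:wild}}
\newtheorem*{corRaag}{Corollary \ref{cor:raag}}
\newtheorem*{corHyp}{Corollary \ref{cor:hyp}}
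\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Finitely generated normal subgroups and virtual fibring]{On finitely generated normal subgroups of RFRS groups and virtual fibring over free abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Gaboriau and Kielak, an infinite finitely generated virtually RFRS group virtually maps onto $\Z$ with finitely generated kernel exactly when its first $L^2$-Betti number vanishes. We extend both implications to quotients of higher rank.

Suppose that a finitely generated group maps onto $\Z^k$ and that the kernel has positive first $L^2$-Betti number. We prove that every quotient by a finitely generated normal subgroup which is not virtually abelian has polynomial growth of degree at most $k$. For virtually RFRS groups that are not virtually abelian, such kernels are the only obstruction to virtually mapping onto $\Z^{k+1}$ with finitely generated kernel. There is a similar criterion for kernels of type $\FP_n(\Q)$.

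As corollaries, we find the possible ranks for all right-angled Artin groups, and we show that closed arithmetic hyperbolic manifolds of simplest type and dimension at least four virtually fibre algebraically over $\Z^k$ for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

Schreier proved that a free group has no nontrivial finitely generated normal subgroup of infinite index \cite{Schreier}. Gaboriau showed that the same holds for infinite finitely generated normal subgroups of any group with positive first $L^2$-Betti number \cite[Th\'eor\`eme 6.8]{Gaboriau}. Kielak proved a converse for virtually RFRS groups, a class that includes all subgroups of right-angled Artin groups (RAAGs). If such a group is infinite and finitely generated and its first $L^2$-Betti number vanishes, then a finite index subgroup maps onto $\Z$ with finitely generated kernel \cite{Kielak}.

These results decide whether there is an infinite quotient with finitely generated kernel, but not how large it can be. Casals-Ruiz and Lopez de Gamiz Zearra proved that the quotient of a RAAG by a finitely generated normal subgroup is virtually abelian, provided that the subgroup meets every direct factor \cite{CL}. At the other extreme, every finitely presented group is the quotient of a virtually special hyperbolic group by a finitely generated normal subgroup \cite{HW}. In view of this contrast and of the theorems of Gaboriau and Kielak, it is asked in \cite{CL} which groups have only virtually abelian quotients by nontrivial finitely generated normal subgroups.

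The aim of this paper is to show that the size of these quotients is governed by the $L^2$-Betti numbers of coabelian subgroups. Our first result holds for all finitely generated groups.

\begin{thmGrowth}
Let $G$ be a finitely generated group with a normal subgroup $P$ such that $G/P\cong\Z^k$ and $\bt_1(P)>0$. Let $N$ be a finitely generated normal subgroup of $G$ such that $N\cap P$ is infinite. Then $G/N$ has polynomial growth of degree at most $k$. In particular it is virtually nilpotent, and it is virtually abelian if $k\le 3$.
\end{thmGrowth}

For $k=0$ this is the statement of Gaboriau quoted above. The intersection $N\cap P$ is infinite whenever $N$ is not virtually abelian. The two factors of $F_2\times\Z^k$ show that the bound is sharp and that the hypothesis on $N\cap P$ is needed.

We say that $P<G$ is \emph{virtually coabelian of corank $k$} if it is the kernel of an epimorphism from a finite index subgroup of $G$ onto $\Z^k$. Let $n\geq1$ and let $G$ be of type $\FP_n(\Q)$. We define $r_n(G)\in\{0,1,\dots,\infty\}$ to be the supremum of the coranks of the virtually coabelian subgroups of type $\FP_n(\Q)$. Type $\FP_1(\Q)$ is the same as finite generation, so $r_1(G)\geq k$ means that $G$ virtually maps onto $\Z^k$ with finitely generated kernel. Our main result computes these numbers.

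\begin{thmMain}
Let $n\geq 1$ and let $G$ be a virtually RFRS group of type $\FP_n(\Q)$. Then $r_n(G)$ is the least corank of a virtually coabelian subgroup $P<G$ such that $\bt_i(P)\neq0$ for some $i\le n$. If there is no such subgroup, then $r_n(G)=\infty$.
\end{thmMain}

The resulting criterion for $r_n(G)\geq1$ is due to Kielak for $n=1$ and to Fisher \cite{Fisher} for all $n$. The two theorems together give the following characterisation.

\begin{corChar}
Let $G$ be a finitely generated virtually RFRS group that is not virtually polycyclic, and let $k\geq0$. The following are equivalent.
\begin{enumerate}
\item If $H<G$ has finite index and $N\lhd H$ is finitely generated and not virtually abelian, then $H/N$ has polynomial growth of degree at most $k$.
\item No finite index subgroup of $G$ maps onto $\Z^{k+1}$ with finitely generated kernel.
\item Some virtually coabelian subgroup of corank at most $k$ has positive first $L^2$-Betti number.
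\end{enumerate}
\end{corChar}

For $k\le3$ the quotients in (1) are virtually abelian. So for RFRS groups this answers a version of the question of \cite{CL} that is uniform over finite index subgroups. It does not settle the question itself, which allows abelian quotients of unbounded rank.

It follows that one large quotient forces abelian quotients of every rank.

\begin{corWild}
Let $G$ be a finitely generated virtually RFRS group. Suppose that $G$ has a finitely generated normal subgroup $N$ such that $N$ is not virtually abelian and $G/N$ is not virtually nilpotent. Then $r_1(G)=\infty$.
\end{corWild}

This applies to the hyperbolic groups of \cite{HW} as soon as the prescribed quotient is not virtually nilpotent, even if that quotient has no proper subgroups of finite index.

The finiteness properties of the coabelian subgroups of a RAAG can be read from its defining graph (see \cite{MMV,Roy}). For instance, the RAAG on the pentagon does not map onto $\Z^3$ with finitely generated kernel. Its finite index subgroups behave quite differently.

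\begin{corRaag}
Let $G$ be the RAAG on a finite graph $\Gamma$ that is not complete. Then $r_1(G)$ is the least number of vertices in a clique that separates $\Gamma$. It is $0$ if $\Gamma$ is disconnected, and $\infty$ if no clique separates $\Gamma$.
\end{corRaag}

That the size of a smallest separating clique is a commensurability invariant was proved by Zaremsky \cite{Zaremsky}.

A closed hyperbolic $3$-manifold virtually fibres over the circle \cite{Agol13}, but its fundamental group never maps onto $\Z^2$ with finitely generated kernel \cite{HJ}. In higher dimensions we show that there is no bound on the rank. We say that a cocompact lattice in $\mathrm{Isom}(\Hy^d)$ is \emph{filled by hyperplanes} if it preserves a locally finite family of hyperplanes whose complementary regions are bounded. Cocompact reflection groups have this property. So do cocompact arithmetic lattices of simplest type \cite{BHW}, and hence all cocompact arithmetic lattices when $d$ is even.

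\begin{corHyp}
Let $G<\mathrm{Isom}(\Hy^d)$ be a cocompact lattice that is filled by hyperplanes. If $d\geq 2n+2$, then $r_n(G)=\infty$. In particular, if $d\geq4$, then for every $k$ some finite index subgroup of $G$ maps onto $\Z^k$ with finitely generated kernel.
\end{corHyp}

The case of quotient $\Z$ follows from \cite{Kielak,Fisher} (see also \cite{LMP}). For even $d$ the range of $n$ is optimal, because $\bt_{d/2}(G)\neq0$.

The epimorphisms in Theorem \ref{thm:main} come from applying Kielak's theorem on chain complexes to successive kernels. The main new ingredients are the matching obstruction (Lemma \ref{lem:growth}) and a method for proving that the $L^2$-Betti numbers of all coabelian subgroups of a given corank vanish (Proposition \ref{prop:good}). The first follows the algebraic approach to Gaboriau's theorem (see \cite{Luck,PT}), with the growth of a dimension taking the place of its finiteness. The second uses a dimension count of a kind familiar for modules over crossed products (see \cite{BG}).

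We do not know whether nonabelian nilpotent quotients really occur.

\begin{question}
Is the quotient $G/N$ in Theorem \ref{thm:growth} always virtually abelian?
\end{question}

Every finite value of $r_1$ is attained by a RAAG. For hyperbolic groups we ask:

\begin{question}
Is there a virtually special hyperbolic group $G$ with $1<r_1(G)<\infty$?
\end{question}

\section{Coabelian subgroups}

We start with the facts on $L^2$-homology that we need, for which we refer to \cite[Chapters 6 and 8]{Luck}.

Let $L$ be a countable group, $\N(L)$ its von Neumann algebra and $\U(L)$ the algebra of affiliated operators. The ring $\U(L)$ is an Ore localisation of $\N(L)$. Each of its finitely generated left ideals is generated by a projection, so all its modules are flat. Left $\U(L)$-modules have a dimension $\dim_L$, which is additive on exact sequences, continuous on directed unions and preserved by induction to a larger group.

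If $R$ is a ring containing $\Q L$, then $H_i(L;R)$ is the homology of $R\otimes_{\Q L}C$, where $C$ is a free resolution of $\Q$. It is a left $R$-module. By definition $\bt_i(L)=\dim_LH_i(L;\U(L))$. The vanishing of this number is a commensurability invariant, and $\bt_0(L)=0$ if and only if $L$ is infinite.

\begin{definition}
A group $G$ is \emph{RFRS} if it has a chain $G=G_0>G_1>\cdots$ of finite index normal subgroups with trivial intersection, such that $G_{j+1}$ contains the kernel of $G_j\to H_1(G_j;\Q)$ for every $j$.
\end{definition}

This property passes to subgroups, and RAAGs are virtually RFRS \cite{Agol08}. Let $G$ be a countable RFRS group. We use the following facts (see \cite[Sections 2 and 4]{Kielak} and \cite[Chapter 10]{Luck}).
\begin{itemize}
\item For $L<G$, the division closure $\D(L)$ of $\Q L$ in $\U(L)$ is a skew field, and $\bt_i(L)$ is the dimension of $H_i(L;\D(L))$ over it.
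\item For $K\lhd G$ and $L<G$, let $\D(K)L$ be the subring of $\D(G)$ generated by $\D(K)$ and $L$. Any transversal of $K$ in $LK$ is a $\D(K)$-basis of this ring. If $LK/K$ is free abelian of finite rank, then $\D(K)L$ is a Noetherian domain with skew field of fractions $\D(LK)$.
\end{itemize}

The obstructions in both theorems come from the next lemma, which holds for arbitrary groups.

\begin{lemma}\label{lem:growth}
Let $G$ be a finitely generated group and let $\varphi\colon G\to\Z^k$ be an epimorphism with kernel $P$. Let $N\lhd G$ be finitely generated and of type $\FP_i(\Q)$, and put $K=N\cap P$. Suppose that there is $m\in H_i(K;\U(K))$ whose image $\overline m\in H_i(P;\U(P))$ satisfies
\[
\delta:=\dim_P\big(\U(P)\,\overline m\big)>0 .
\]
Then $G/N$ has polynomial growth of degree at most $k$.
\end{lemma}

\begin{proof}
The group $G$ acts on $H_i(K;\U(K))$ by conjugation. On the level of a free resolution over $\Q G$, the action is $g\cdot(u\otimes x)=gug^{-1}\otimes gx$. This formula shows that $\overline{p\cdot m}=p\,\overline m$ for $p\in P$.

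Fix a word metric on $G$. Let $M_t$ be the $\U(K)$-submodule generated by the classes $g\cdot m$ with $|g|\le t$, and let $\rho$ be the rank of $\varphi(N)$. We bound the dimension of $M_t$ from both sides.

We first show that
\begin{equation}\label{eq:upper}
\dim_KM_t=O(t^\rho).
\end{equation}
Let $C$ be a free resolution of $\Q$ over $\Q N$ in which $C_i$ has finite rank $s$. It is also a free resolution over $\Q K$. Since $N/K\cong\varphi(N)$, we have
\[
\U(K)\otimes_{\Q K}C_i=\bigoplus_{a\in\varphi(N)}\U(K)^s .
\]
For each $g\in G$ there is an augmentation-preserving chain map $f_g\colon C\to C$ such that $f_g(yx)=gyg^{-1}f_g(x)$ for $y\in N$ and $x\in C$. The action of $g$ on homology is induced by $u\otimes x\mapsto gug^{-1}\otimes f_g(x)$. Now $\varphi(gyg^{-1})=\varphi(y)$ and $C_i$ has finite rank. So this map sends the summand indexed by $a$ into the summands at distance at most $c_g$ from $a$, where $c_g$ does not depend on $a$.

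We apply this to the generators of $G$ and their inverses. It follows that every class $g\cdot m$ with $|g|\le t$ is represented by a cycle supported on a ball of radius $O(t)$ about the origin of $\varphi(N)$. Hence $M_t$ is a subquotient of a free module of rank $O(t^\rho)$, which proves \eqref{eq:upper}.

Next let $T\subset P$ be a set of elements of length at most $t$ that lie in distinct cosets of $K$. We claim that
\begin{equation}\label{eq:lower}
\dim_KM_t\geq\delta|T| .
\end{equation}
The annihilator $I$ of $\overline m$ is a left ideal of $\U(P)$ of dimension $1-\delta$. It is the directed union of the ideals generated by the projections that it contains. Let $1-e$ be the supremum of these projections. Then $e\in\N(P)$ is a projection with $\tr(e)=\delta$ and $Ie=0$.

Let $E\colon\N(P)\to\N(K)$ be the conditional expectation, and consider the matrix
\[
Y=\big(E(p\,e\,q^{-1})\big)_{p,q\in T}.
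\]
It describes the compression to $\ell^2(KT)$ of right multiplication by $e$ on $\ell^2(P)$. Thus $0\le Y\le1$, and the trace of $Y$ is $\delta|T|$. So the row space of $Y$ over $\U(K)$ has dimension at least $\delta|T|$.

Suppose that $\sum_{p\in T}u_p(p\cdot m)=0$ with $u_p\in\U(K)$. Then $\sum u_pp\in I$, so $\sum u_ppe=0$. We clear denominators on the left, multiply on the right by $q^{-1}$ and apply $E$. This gives $(u_p)_{p\in T}\,Y=0$. Hence the submodule generated by the classes $p\cdot m$, $p\in T$, maps onto the row space of $Y$, and \eqref{eq:lower} follows.

By \eqref{eq:upper} and \eqref{eq:lower}, the elements of $P$ of length at most $t$ meet only $O(t^\rho)$ cosets of $K$. Let $B_t$ be the ball of radius $t$ in $G/N$. Suppose that $g\in PN$ and $|g|\le 2t$. Subgroups of $\Z^k$ are undistorted, so there is $y\in N$ of length $O(t)$ with $\varphi(y)=\varphi(g)$. Then $gN$ is represented by the element $gy^{-1}\in P$, which has length $O(t)$. Therefore
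\[
|B_{2t}\cap (PN/N)|=O(t^\rho).
\]
The image of $B_t$ in $G/PN=\Z^k/\varphi(N)$ has $O(t^{k-\rho})$ elements. Each fibre of this map has at most $|B_{2t}\cap(PN/N)|$ elements. We conclude that $|B_t|=O(t^k)$.
\end{proof}

\begin{theorem}\label{thm:growth}
Let $G$ be a finitely generated group with a normal subgroup $P$ such that $G/P\cong\Z^k$ and $\bt_1(P)>0$. Let $N$ be a finitely generated normal subgroup of $G$ such that $N\cap P$ is infinite. Then $G/N$ has polynomial growth of degree at most $k$. In particular it is virtually nilpotent, and it is virtually abelian if $k\le 3$.
\end{theorem}

\begin{proof}
Put $K=N\cap P$. The Lyndon--Hochschild--Serre spectral sequence gives an exact sequence of $\U(P)$-modules
\[
H_1(K;\U(P))\longrightarrow H_1(P;\U(P))\longrightarrow H_1\big(P/K;H_0(K;\U(P))\big).
\]
Since $K$ is infinite, $H_0(K;\U(P))$ has dimension zero. The last term is a subquotient of a direct sum of copies of this module, so it has dimension zero as well. By flatness, the first term is $\U(P)\otimes_{\U(K)}H_1(K;\U(K))$.

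Hence the image of $H_1(K;\U(K))$ generates a submodule of $H_1(P;\U(P))$ of dimension $\bt_1(P)>0$. By continuity and additivity of the dimension, the image of some single class generates a submodule of positive dimension. Lemma \ref{lem:growth} now bounds the growth of $G/N$.

By Gromov's theorem \cite{Gromov}, $G/N$ is virtually nilpotent. By the Bass--Guivarc'h formula, a nilpotent group with growth of degree at most $3$ is virtually abelian.
\end{proof}

To construct epimorphisms we use two results on Novikov homology. For a homomorphism $\psi\colon L\to\mathbb R$, the \emph{Novikov ring} $\widehat{\Q L}^{\psi}$ consists of the formal sums whose support meets each set $\psi^{-1}((-\infty,t])$ in finitely many elements.

\begin{theorem}[{\cite[Theorem 5.2]{Kielak}}]\label{thm:kielak}
Let $G$ be a finitely generated RFRS group and let $C$ be a nonnegative chain complex of free $\Q G$-modules. Suppose that for all $i\le n$ the module $C_i$ is finitely generated and $H_i(\D(G)\otimes_{\Q G}C)=0$. Then there are a finite index subgroup $H<G$ and a nonempty open set $U=-U\subset H^1(H;\mathbb R)$ such that
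\[
H_i\big(\widehat{\Q H}^{\psi}\otimes_{\Q H}C\big)=0\quad\text{for all }\psi\in U\text{ and }i\le n .
\]
\end{theorem}

\begin{theorem}[Bieri--Renz and Sikorav, see {\cite[Sections 5 and 6]{Fisher}}]\label{thm:sikorav}
Let $L$ be of type $\FP_n(\Q)$ and let $\psi\colon L\to\Z$ be a nonzero homomorphism. If $H_i(L;\widehat{\Q L}^{\pm\psi})=0$ for both signs and all $i\le n$, then $\ker\psi$ is of type $\FP_n(\Q)$.
\end{theorem}

They yield the following relative form of Kielak's fibring theorem.

\begin{proposition}\label{prop:step}
Let $G$ be a finitely generated RFRS group. Let $N<G$ be a subgroup of type $\FP_n(\Q)$ with $\bt_i(N)=0$ for all $i\le n$. Then there are a finite index subgroup $H<G$ and a homomorphism $\psi\colon H\to\Z$ such that $\psi(N\cap H)\neq0$ and $N\cap\ker\psi$ is of type $\FP_n(\Q)$.
\end{proposition}

\begin{proof}
Let $C$ be a free resolution of $\Q$ over $\Q N$ that is finitely generated in degrees at most $n$. The induced complex $\Q G\otimes_{\Q N}C$ satisfies the hypotheses of Theorem \ref{thm:kielak}, since
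\[
H_i(\D(G)\otimes_{\Q N}C)=\D(G)\otimes_{\D(N)}H_i(N;\D(N))=0\quad\text{for }i\le n .
\]
Let $H$ and $U$ be given by that theorem. Choose a rational class in $U$ and let $\psi$ be a positive multiple of it that is integral. Put $N'=N\cap H$.

As a $(\Q H,\Q N)$-bimodule, $\Q G$ has the direct summand $\Q[HN]\cong\Q H\otimes_{\Q N'}\Q N$. Therefore $H_i(N';\widehat{\Q H}^{\pm\psi})=0$ for $i\le n$. The sums supported on $N'$ form a direct summand of the right $\Q N'$-module $\widehat{\Q H}^{\pm\psi}$. Hence
\[
H_i\big(N';\widehat{\Q N'}^{\pm\psi}\big)=0\quad\text{for }i\le n .
\]
If $\psi$ vanished on $N'$, this group would be $\Q$ for $i=0$. So $\psi(N')\neq0$, and Theorem \ref{thm:sikorav} applies to $N'$.
\end{proof}

We are now ready for the main result.

\begin{theorem}\label{thm:main}
Let $n\geq 1$ and let $G$ be a virtually RFRS group of type $\FP_n(\Q)$. Then $r_n(G)$ is the least corank of a virtually coabelian subgroup $P<G$ such that $\bt_i(P)\neq0$ for some $i\le n$. If there is no such subgroup, then $r_n(G)=\infty$.
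\end{theorem}

\begin{proof}
Let $c$ be the least corank in the statement, with $c=\infty$ if there is no such subgroup. Intersecting a virtually coabelian subgroup with a finite index subgroup of $G$ does not change its corank, its finiteness properties or the vanishing of its $L^2$-Betti numbers. So we may assume that $G$ is RFRS.

We first show that $r_n(G)\le c$. Let $N$ be virtually coabelian of corank $r$ and of type $\FP_n(\Q)$. Let $P$ be virtually coabelian of corank $k$, with $\bt_i(P)\ne0$ for some $i\le n$. After passing to a finite index subgroup, we may assume that $G/N\cong\Z^r$ and $G/P\cong\Z^k$.

Put $K=N\cap P$. Then $P/K$ is free abelian of finite rank. By Shapiro's lemma and the flatness of Ore localisations,
\[
H_i(P;\D(P))=\D(P)\otimes_{\D(K)P}H_i(K;\D(K)).
\]
Hence some class in $H_i(K;\D(K))$ has nonzero image in $H_i(P;\D(P))$. Its image in
\[
H_i(P;\U(P))=\U(P)\otimes_{\D(P)}H_i(P;\D(P))
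\]
generates a free module of rank one. By Lemma \ref{lem:growth}, the group $\Z^r$ has growth of degree at most $k$. Thus $r\le k$.

For the other inequality, we show by induction that for every integer $j\le c$ there is a virtually coabelian subgroup of corank $j$ and of type $\FP_n(\Q)$. For $j=0$ we take $G$. Suppose that $j<c$ and that $\varphi\colon G'\to\Z^j$ is an epimorphism from a finite index subgroup, whose kernel $N$ is of type $\FP_n(\Q)$. By the definition of $c$, we have $\bt_i(N)=0$ for all $i\le n$.

Let $H<G'$ and $\psi$ be given by Proposition \ref{prop:step}. The image of $(\varphi,\psi)\colon H\to\Z^{j+1}$ has rank $j+1$, because $\psi$ does not vanish on $N\cap H$. The kernel is $N\cap\ker\psi$, which is of type $\FP_n(\Q)$. This completes the induction.
\end{proof}

\section{Independent subgroups}

To apply Theorem \ref{thm:main}, we need to control the $L^2$-Betti numbers of all coabelian subgroups of a given corank $k$. In this section we turn a nonzero Betti number into a nonzero cohomology class with coefficients in a module $V$. We then show that among any $k+1$ independent subgroups from a prescribed list, there is one on which cohomology with coefficients in $V$ vanishes whenever $L^2$-homology does.

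\begin{definition}\label{def:ind}
Subgroups $L_0,\dots,L_k$ of $G$ are \emph{independent in $G$} if there is a finite index subgroup $G'<G$ such that the subspaces of $H_1(G';\Q)$ spanned by the images of $L_0\cap G',\dots,L_k\cap G'$ form a direct sum.
\end{definition}

\begin{proposition}\label{prop:good}
Let $G$ be a finitely generated RFRS group. Let $P\lhd G$ satisfy $G/P\cong\Z^k$ and $\bt_i(P)\neq0$. Let $\mathcal F_1,\dots,\mathcal F_s$ be families, each consisting of $k+1$ subgroups that are independent in $G$. Then there are a finite index normal subgroup $H\lhd G$, a $\Q H$-module $V$ and a collection of subgroups of $G$, called \emph{good}, with the following properties.
\begin{enumerate}
\item $H^i(H;V)\neq0$.
\item Subgroups and $H$-conjugates of good subgroups are good.
\item If $L<H$ is good and $\bt_q(L)=0$, then $H^q(L;V)=0$.
\item For every $g\in G$ and every $j$, the family $g\mathcal F_jg^{-1}$ has a good member.
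\end{enumerate}
\end{proposition}

\begin{proof}
For each $\mathcal F_j$ choose a subgroup $G'$ as in Definition \ref{def:ind}. Let $H$ be a finite index normal subgroup of $G$ contained in all of them. Put
\[
P'=P\cap H,\qquad K=\ker\big(H\to H_1(H;\Q)\big),\qquad R=\D(K)H .
\]
Note that $K<P'$. For $L<H$, let $S_L$ be the set of nonzero elements of $\D(K)L$. It depends only on $LK$, which is normal in $H$. So $S_L$ is an Ore set of $\D(K)L$ that is invariant under conjugation by $H$. Hence it is an Ore set of $R$, and $S_L^{-1}R=\D(LK)H$. In particular, the $S_L$-torsion elements of any $R$-module form a submodule.

Let $M=H_i(H;R)$. By Shapiro's lemma,
\[
S_{P'}^{-1}M=H_i(H;\D(P')H)=H_i(P';\D(P'))\neq0 .
\]
So the quotient of $M$ by its $S_{P'}$-torsion is nonzero. Since $R$ is Noetherian, this quotient contains a uniform submodule, that is, a nonzero submodule in which any two nonzero submodules intersect nontrivially. Let $V$ be the injective hull of that submodule. Then $V$ is uniform, it has no $S_{P'}$-torsion, and $\Hom_R(M,V)\neq0$.

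We call $L<G$ good if $V$ has no $S_{L\cap H}$-torsion. Property (2) is immediate. Since $V$ is injective, for every $L<H$ we have
\begin{equation}\label{eq:uct}
H^q(L;V)=\Hom_R\big(H_q(L;R),V\big).
\end{equation}
Taking $L=H$ gives (1).

Suppose that $L<H$ is good and $\bt_q(L)=0$. The ring $S_L^{-1}R$ contains the skew field $\D(L)$, so
\[
S_L^{-1}H_q(L;R)=S_L^{-1}R\otimes_{\D(L)}H_q(L;\D(L))=0 .
\]
Thus $H_q(L;R)$ is $S_L$-torsion, and (3) follows from \eqref{eq:uct}.

It remains to prove (4). Suppose that no member of $g\mathcal F_jg^{-1}=\{L_0,\dots,L_k\}$ is good. Since $V$ is uniform, the corresponding $k+1$ torsion submodules have a common element $v\neq0$. So there are $f_l\in S_{L_l\cap H}$ with $f_lv=0$ for $l=0,\dots,k$.

Since $H$ is normal, it is contained in a subgroup $G'$ that satisfies Definition \ref{def:ind} for $L_0,\dots,L_k$. Let $B_0,\dots,B_k$ be the resulting independent subspaces of $H_1(G';\Q)$. Let $K'$ be the kernel of $H\to H_1(G';\Q)$, so that $K<K'<P'$. The group $A=H/K'$ is a lattice in $H_1(G';\Q)$, say of rank $b$, and its subgroup $P'/K'$ has rank $b-k$. We choose a lift $\widetilde a\in H$ of each $a\in A$. Then $f_l$ is a nonzero $\D(K')$-linear combination of lifts of elements of $A\cap B_l$. We call the set of elements that occur its support.

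Choose a basis of $H_1(G';\Q)$ containing a basis of each $B_l$. Let $A_t$ be the set of elements of $A$ all of whose coordinates have absolute value at most $t$. The module $V$ embeds in $S_{P'}^{-1}V$, which is a module over $\D(P')H$. Inside it consider the $\D(K')$-vector space
\[
E_t=\sum_{a\in A_t}\D(K')\,\widetilde a\,v .
\]
The vectors $\widetilde av$ with $a\in P'/K'$ are linearly independent over $\D(K')$, since a nonzero element of the skew field $\D(P')$ cannot kill $v$. Hence $\dim E_t\geq\varepsilon t^{b-k}$ for some $\varepsilon>0$ and all large $t$.

On the other hand, order $A$ lexicographically, and let $a_l$ be the largest element in the support of $f_l$. For $a\in A_t$, the relation $\widetilde a\,\widetilde a_l^{\,-1}f_lv=0$ expresses $\widetilde av$ in terms of vectors indexed by elements smaller than $a$. These elements differ from $a$ only in the $B_l$-coordinates, and by at most a constant $c$. So they lie in $A_t$, unless some $B_l$-coordinate of $a$ has absolute value greater than $t-c$.

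By induction on the order, $E_t$ is spanned by the vectors $\widetilde av$ such that $a\in A_t$ has, for every $l$, a $B_l$-coordinate of absolute value greater than $t-c$. This confines $k+1$ distinct coordinates of $a$ to sets of bounded size. Hence $\dim E_t=O(t^{b-k-1})$, which contradicts the lower bound.
\end{proof}

\section{Corollaries of the main result}

We begin with the consequences for general RFRS groups.

\begin{corollary}\label{cor:char}
Let $G$ be a finitely generated virtually RFRS group that is not virtually polycyclic, and let $k\geq0$. The following are equivalent.
\begin{enumerate}
\item If $H<G$ has finite index and $N\lhd H$ is finitely generated and not virtually abelian, then $H/N$ has polynomial growth of degree at most $k$.
\item No finite index subgroup of $G$ maps onto $\Z^{k+1}$ with finitely generated kernel.
\item Some virtually coabelian subgroup of corank at most $k$ has positive first $L^2$-Betti number.
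\end{enumerate}
\end{corollary}

\begin{proof}
Since $G$ is not virtually polycyclic, a finitely generated virtually coabelian subgroup is not virtually abelian. So (1) implies (2).

If (2) holds, then $r_1(G)\le k$. By Theorem \ref{thm:main}, there is a virtually coabelian subgroup $P$ of corank at most $k$ with $\bt_0(P)\neq0$ or $\bt_1(P)\neq0$. Since $G$ is not virtually abelian, $P$ is infinite. This gives (3).

Finally, let $P$ be as in (3), and let $H$ and $N$ be as in (1). After intersecting with a finite index subgroup, we may assume that $P\lhd H$ and that $H/P$ is free abelian of rank at most $k$. If $N\cap P$ were finite, then $N$ would be finitely generated and finite-by-abelian, hence virtually abelian. So Theorem \ref{thm:growth} applies.
\end{proof}

\begin{corollary}\label{cor:wild}
Let $G$ be a finitely generated virtually RFRS group. Suppose that $G$ has a finitely generated normal subgroup $N$ such that $N$ is not virtually abelian and $G/N$ is not virtually nilpotent. Then $r_1(G)=\infty$.
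\end{corollary}

\begin{proof}
The proof that (2) implies (1) in Corollary \ref{cor:char} only used that $G$ is not virtually abelian. By Gromov's theorem, (1) fails for every $k$. Hence so does (2).
\end{proof}

We turn to RAAGs. The \emph{extension graph} $\Gamma^e$ of Kim and Koberda \cite{KK} has as vertices the conjugates of the standard generators, and two of them are adjacent when they commute. The RAAG acts on it by conjugation, and $\Gamma^e$ is the union of the copies $g\Gamma g^{-1}$ of $\Gamma$.

\begin{lemma}\label{lem:ext}
Let $G$ be the RAAG on a finite graph $\Gamma$ that is not complete.
\begin{enumerate}
\item Let $x_0,\dots,x_k$ be distinct vertices of $\Gamma^e$ and let $G_0<G$ have finite index. Then the subgroups $\langle x_l\rangle\cap G_0$ are independent in $G_0$.
\item If no clique with at most $k$ vertices (including the empty one) separates $\Gamma$, then no set of at most $k$ vertices separates $\Gamma^e$.
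\end{enumerate}
\end{lemma}

\begin{proof}
(1) The centraliser of a standard generator $v$ is the subgroup generated by its star $st(v)$. It is a retract of the residually finite group $G$, so it is separable. Distinct standard generators are not conjugate. Hence there is a finite index normal subgroup $G'\lhd G$, contained in $G_0$, such that $x_0,\dots,x_k$ lie in distinct $G'$-orbits.

Let $X$ be the vertex set of $\Gamma^e$. Adjacent generators fix each other in $X$, so the assignment $v\mapsto v$ extends to a derivation $G\to\Z[X]$. It induces a homomorphism $G'\to\Z[G'\backslash X]$. If $x\in X$ and $x^j\in G'$, this homomorphism sends $x^j$ to $j$ times the orbit of $x$. So the powers of $x_0,\dots,x_k$ that lie in $G'$ span independent lines in $H_1(G';\Q)$.

(2) Suppose that $T$ is a separating set of least cardinality and that $|T|\le k$. By minimality, every vertex of $T$ has a neighbour in every component of $\Gamma^e\setminus T$.

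We first show that $T$ is a clique. Suppose that $t,t'\in T$ do not commute. Choose neighbours $x,y$ of $t$ in different components, and a path $\gamma$ from $x$ to $y$ that meets $T$ only in $t'$. Since $t$ fixes $x$ and $y$, each set $t^jTt^{-j}$ separates them, and so meets $\gamma$. The vertices of $T$ that commute with $t$ are fixed by $t$ and do not lie on $\gamma$. The other vertices of $T$ have free $\langle t\rangle$-orbits, because roots are unique in $G$. So $t^jTt^{-j}$ meets $\gamma$ for only finitely many $j$, a contradiction.

Since $T$ is a clique, each graph $g\Gamma g^{-1}\setminus T$ is connected. For a standard generator $v$, the copies of $\Gamma$ indexed by $g$ and $gv$ both contain $g\,st(v)\,g^{-1}$. This set is not contained in $T$. Otherwise $st(v)$ would be a clique with at most $k$ vertices, and the link of $v$ would separate $\Gamma$. It follows that $\Gamma^e\setminus T$ is connected, contrary to the choice of $T$.
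\end{proof}

\begin{corollary}\label{cor:raag}
Let $G$ be the RAAG on a finite graph $\Gamma$ that is not complete. Then $r_1(G)$ is the least number of vertices in a clique that separates $\Gamma$. It is $0$ if $\Gamma$ is disconnected, and $\infty$ if no clique separates $\Gamma$.
\end{corollary}

\begin{proof}
A separating clique with $k$ vertices gives a proper splitting $G=G_1\ast_{\Z^k}G_2$ and a retraction $G\to\Z^k$. The kernel $P$ of the retraction is the free product of the infinite groups $P\cap G_1$ and $P\cap G_2$. So $\bt_1(P)\geq1$, and $r_1(G)\le k$ by Theorem \ref{thm:main}.

Conversely, suppose that no clique with at most $k$ vertices separates $\Gamma$. Let $P$ be virtually coabelian of corank $k$. It is infinite, since $G$ contains $F_2$. By Theorem \ref{thm:main}, it suffices to show that $\bt_1(P)=0$. Assume the contrary. We may suppose that $P$ is normal in a finite index RFRS subgroup $G_0$, with $G_0/P\cong\Z^k$.

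Let $\Sigma$ be a finite generating set of $G_0$ that contains $1$. The graph $\Gamma^e$ is infinite, so we can choose a set $\mathcal A$ of $k+1$ of its vertices. By Lemma \ref{lem:ext}(2) and Menger's theorem, any two distinct nonadjacent vertices of $\Gamma^e$ are joined by $k+1$ paths with disjoint interiors. Let $\Delta$ be a finite induced subgraph that contains $\bigcup_{\sigma\in\Sigma}\sigma\mathcal A\sigma^{-1}$, together with such paths for all pairs of distinct nonadjacent vertices in this union.

By Lemma \ref{lem:ext}(1), we may apply Proposition \ref{prop:good} to $G_0$, with $i=1$ and with one family for each set of $k+1$ vertices of $\Delta$. Call a vertex $x$ good if $\langle x\rangle\cap G_0$ is good. For every $g\in G_0$, at most $k$ vertices of $g\Delta g^{-1}$ fail to be good. It follows that $g\mathcal Ag^{-1}$ contains a good vertex. Moreover, for $\sigma\in\Sigma$, any good vertex of $g\mathcal Ag^{-1}$ is joined to any good vertex of $g\sigma\mathcal A(g\sigma)^{-1}$ by a path of good vertices. So the set $X_0$ of good vertices in $\bigcup_{g\in G_0}g\mathcal Ag^{-1}$ is nonempty and $H$-invariant, and any two of its elements are joined by a path of good vertices.

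A nonzero class in $H^1(H;V)$ defines an affine action of $H$ on $V$ with no fixed point. Let $x$ be a good vertex. All the $L^2$-Betti numbers of the infinite cyclic group $\langle x\rangle\cap H$ vanish, so its cohomology with coefficients in $V$ vanishes in degrees $0$ and $1$. Hence it has a unique fixed point $v_x\in V$.

If $x$ and $y$ are good and adjacent, they commute, and uniqueness gives $v_x=v_y$. Thus $v_x$ is the same point for all $x\in X_0$. Since $h\cdot v_x=v_{hxh^{-1}}$ for $h\in H$, this point is fixed by $H$, a contradiction.
\end{proof}

Our last corollary concerns hyperbolic lattices. Its proof uses the following known results.
\begin{itemize}
\item A cocompact lattice that is filled by hyperplanes acts properly and cocompactly on a CAT(0) cube complex \cite{BW}, so it is virtually compact special \cite{Agol13}. In particular it is virtually RFRS.
\item A quasiconvex subgroup of a compact special hyperbolic group is a retract of a finite index subgroup \cite{HW}.
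\item Finitely many convex cocompact subgroups of $\mathrm{Isom}(\Hy^d)$ with pairwise disjoint limit sets have finite index subgroups that generate their free product, and this free product is convex cocompact. This is a form of Klein's combination theorem (see \cite{DKL}).
\item If $L$ acts freely, properly and cocompactly by isometries on $\Hy^e$, then $\bt_q(L)=0$ unless $2q=e$ \cite{Dodziuk}.
\end{itemize}

\begin{corollary}\label{cor:hyp}
Let $G<\mathrm{Isom}(\Hy^d)$ be a cocompact lattice that is filled by hyperplanes. If $d\geq 2n+2$, then $r_n(G)=\infty$. In particular, if $d\geq4$, then for every $k$ some finite index subgroup of $G$ maps onto $\Z^k$ with finitely generated kernel.
\end{corollary}

\begin{proof}
Suppose that $r_n(G)$ is finite. By Theorem \ref{thm:main}, there are $i\le n$ and a virtually coabelian subgroup $P$ with $\bt_i(P)\neq0$. After passing to a finite index subgroup, we may assume that $G$ is compact special and RFRS, that $P\lhd G$, and that $G/P\cong\Z^k$.

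Let $\mathcal W_0$ be the given family of hyperplanes. It is locally finite and $G$ is cocompact. So whenever finitely many members of $\mathcal W_0$ intersect, the intersection of their stabilisers acts cocompactly on their intersection.

We first note that if $W_0,\dots,W_k\in\mathcal W_0$ have pairwise disjoint closures in $\Hy^d\cup\partial\Hy^d$, then their stabilisers $L_0,\dots,L_k$ are independent in $G$. Indeed, suitable finite index subgroups $L_l'<L_l$ generate a quasiconvex free product, and this is a retract of a finite index subgroup $G'<G$. Hence $\bigoplus_lH_1(L_l';\Q)$ injects into $H_1(G';\Q)$. The groups $L'_l$ and $L_l\cap G'$ span the same subspace, which gives independence.

Choose a closed ball $\Omega$ with $G\Omega=\Hy^d$, whose centre $o$ lies on no member of $\mathcal W_0$. Let $\xi\in\partial\Hy^d$. Since the complementary regions are bounded, the ray from $o$ to $\xi$ crosses infinitely many members of $\mathcal W_0$. Each of them cuts off an open neighbourhood of $\xi$, and by local finiteness they converge to $\xi$. So we can choose $k+1$ of them that have pairwise disjoint closures and that all separate $\Omega$ from a neighbourhood of $\xi$. By compactness, there are finitely many such families $\mathcal F_1,\dots,\mathcal F_s$ such that every point of $\partial\Hy^d$ is separated from $\Omega$ by all the members of one of them.

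We apply Proposition \ref{prop:good} to the corresponding families of stabilisers, and obtain $H$ and $V$. Let $\mathcal W\subset\mathcal W_0$ be the $H$-invariant set of hyperplanes with good stabiliser. Each family $g\mathcal F_j$ has a member in $\mathcal W$. Hence every point of $\Hy^d$ is separated from every point at infinity by a member of $\mathcal W$. So the complementary regions of $\mathcal W$ are convex sets that contain no ray, and they are therefore bounded. It follows that the union $Y$ of the hyperplanes in $\mathcal W$ is the $(d-1)$-skeleton of a decomposition of $\Hy^d$ into compact convex polytopes. In particular, $Y$ is $(d-2)$-connected.

Let $C_p$ be the free abelian group on the tuples $\tau=(W_0,\dots,W_p)$ of members of $\mathcal W$ with nonempty intersection. These intersections are contractible, so the chain complex $C$ computes the homology of $Y$. Thus there is a spectral sequence (see \cite[Chapter VII]{Brown})
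\[
E_1^{p,q}=\prod_{\tau}H^q(H_\tau;V)
\]
that converges to $H^{p+q}(H;V)$ in the range $p+q\le d-2$. Here $\tau$ runs over representatives of the $H$-orbits of tuples with $p+1$ entries, and $H_\tau$ is the stabiliser of $\tau$ in $H$.

Let $p+q=i$, and note that $i\le n\le d-2$. The group $H_\tau$ is good, because it is contained in the stabiliser of $W_0$. It acts freely and cocompactly on $W_0\cap\dots\cap W_p$, which is a hyperbolic space of dimension at least
\[
d-1-p\ \geq\ 2n+1-p\ >\ 2q .
\]
Hence $\bt_q(H_\tau)=0$, and so $H^q(H_\tau;V)=0$ by Proposition \ref{prop:good}(3). We conclude that $H^i(H;V)=0$, which contradicts Proposition \ref{prop:good}(1).
\end{proof}

\end{document}
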